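\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rek}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Var}{Var}

\title{The least metric discrepancy of a dilated integer sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Khintchine's almost everywhere lower bound for the discrepancy of $(n\alpha)$ holds for $(a_n\alpha)$, where $(a_n)$ is any sequence of distinct integers. Thus $a_n=n$ is optimal in the metric theory, and no integer sequence has low discrepancy for a set of dilations of positive measure. The bound already holds for the mean square of the discrepancy function.
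\end{abstract}

\maketitle

\section{Introduction}

Let $a_1,a_2,\ldots$ be distinct integers, and for real $\alpha$ let
\[
 \Delta_N(x;\alpha)=\#\{n\le N:\{a_n\alpha\}<x\}-Nx \qquad (0\le x\le1).
\]
The star discrepancy of the first $N$ points is $D_N(\alpha)=N^{-1}\sup_x|\Delta_N(x;\alpha)|$. Weyl proved that $D_N(\alpha)\to0$ for almost all $\alpha$. We ask how fast this can happen when the sequence $(a_n)$ is chosen as favorably as possible.

For $a_n=n$ the rate is classical. If $\psi$ is positive and nondecreasing, a theorem of Khintchine \cite{Kh} (see also \cite{Beck}) says that
\begin{equation}\label{khintchine}
 ND_N(\alpha)\ll_\alpha(\log N)\,\psi(\log\log N)\ \text{ a.e.}
 \quad\Longleftrightarrow\quad \sum_{n\ge1}\frac1{\psi(n)}<\infty.
\end{equation}
Many larger rates are realized by other sequences, as was shown by Aistleitner and Larcher \cite{AL2} and by Berkes, Fukuyama and Nishimura \cite{BFN}, and Baker \cite{Baker} proved that $ND_N(\alpha)\ll N^{1/2}(\log N)^{3/2+\eps}$ almost everywhere for every increasing sequence.

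Much less is known about smaller rates. A power saving in the additive energy of $\{a_1,\dots,a_N\}$ forces $ND_N(\alpha)$ to exceed a power of $N$ infinitely often, for almost all $\alpha$ \cite{AL1,AL3}. Those arguments lose a factor $N^\eps$, so they say nothing about sequences that resemble progressions. As far as we know, the best lower bound valid for all sequences has been Schmidt's \cite{Schmidt}: any sequence of points at all has $ND_N\gg\log N$ infinitely often. This leaves open whether some $(a_n)$ does better than $a_n=n$, and even whether $(a_n\alpha)$ can have \emph{low discrepancy}, meaning $ND_N\ll\log N$, for almost every $\alpha$. We answer both questions.

\begin{thm}\label{main}
Let $(a_n)$ be any sequence of distinct integers, and let $\psi$ be positive and nondecreasing with $\sum_n1/\psi(n)=\infty$. Then for almost all $\alpha$,
\[
 \limsup_{N\to\infty}\frac{ND_N(\alpha)}{(\log N)\,\psi(\log\log N)}=\infty .
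\]
The same holds with $ND_N(\alpha)$ replaced by the smaller quantity $\|\Delta_N(\cdot\,;\alpha)\|_2$.
\end{thm}

There is also a finite version, which is uniform in the sequence.

\begin{thm}\label{finite}
If $X$ is sufficiently large and $\log X\le\lambda\le\frac15(\log X)^2$, then
\[
 \meas\Big\{\alpha\in[0,1):\max_{N\le X}\|\Delta_N(\cdot\,;\alpha)\|_2\ge\lambda\Big\}\gg\frac{\log X}{\lambda}.
\]
\end{thm}

\begin{rek}
By \eqref{khintchine}, the condition on $\psi$ in Theorem \ref{main} is exactly the right one. No growth or monotonicity of $(a_n)$ is assumed.
\end{rek}

The choice $\psi(x)=\max(x,1)$ gives the following.

\begin{cor}
For every sequence of distinct integers and almost all $\alpha$, we have $ND_N(\alpha)>\log N\log\log N$ infinitely often. In particular, the $\alpha$ for which $(a_n\alpha)$ has low discrepancy form a null set.
\end{cor}

The Fourier coefficients of $\Delta_N$ are given by the values of a single exponential sum $S_N$ at the multiples of $\alpha$. We therefore look for a small $j$ such that $j\alpha$ falls in the set where $S_N$ is large. This starting point is that of \cite{AHL,AL1}. The difficulty is that we can afford to lose only a constant factor, whereas already for $a_n=n$ the obvious second moment loses a logarithm because of unreduced fractions.

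We take $j=kp$, where $p$ is a large prime and $k$ is much smaller and has no small prime factors. The variable $p$ is handled by a degeneracy argument in a graph of frequencies, related to the spectral bounds in \cite{BLL,Hayes}. For $k$ we need a substitute for the notion of a reduced fraction, and we obtain one from Sanders's form of the Bogolyubov--Ruzsa lemma \cite{Sanders}. In the metric theory of pair correlations, fractions that are far from reduced were discarded in \cite{BCGW}, and Freiman-type theorems were applied in \cite{LS}. In our setting the structure theory turns out to cost nothing: if $|S_N|^2$ has its mass where $|S_N|\approx N/T$, then we lose a power of $\log T$ but gain a factor $T$.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. Integrals, $L^p$ norms and the variance $\Var$ refer to Lebesgue measure on $[0,1)$. For a periodic set of reals with rational period, $\meas$ denotes its density, which is unchanged by dilation. The Wiener norm is $\|F\|_A=\sum_n|\hat F(n)|$. The letter $p$ denotes a prime. From now on all implied constants, and all thresholds implicit in the word ``large'', are absolute unless they visibly depend on $\psi$.

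\section{The connection between discrepancy and exponential sums}

Put
\[
 S_N(y)=\sum_{n\le N}e(a_ny),\qquad
 V_N(\alpha)=\Big(\sum_{j\ge1}\frac{|S_N(j\alpha)|^2}{j^2}\Big)^{1/2}.
\]

\begin{lem}\label{parseval}
We have $ND_N(\alpha)\ge\|\Delta_N(\cdot\,;\alpha)\|_2\ge V_N(\alpha)/5$.
\end{lem}
\begin{proof}
For $j\ne0$ the $j$th Fourier coefficient of $\Delta_N(\cdot\,;\alpha)$ is $S_N(-j\alpha)/(2\pi ij)$. Parseval's identity gives $\|\Delta_N\|_2^2\ge V_N^2/(2\pi^2)$.
\end{proof}

It will be enough to obtain our conclusion on a set of positive measure.

\begin{lem}\label{zeroone}
For any positive numbers $\lambda_N$, the set $U$ of $\alpha$ modulo $1$ with $\limsup V_N(\alpha)/\lambda_N=\infty$ has measure $0$ or $1$.
\end{lem}
\begin{proof}
We have $V_N(2\alpha)\le2V_N(\alpha)$, so $2\alpha\in U$ implies $\alpha\in U$. The doubling map preserves measure and is ergodic.
\end{proof}

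\section{Proof of the main theorem}

Let $\cE(X,\lambda)$ be the set of $\alpha\in[0,1)$ such that $V_N(\alpha)\ge\lambda$ for some power of two $N\in[X^{1/2},X]$. The following theorem bounds the measure of this set from below, in a form that also gives independence between different values of $X$.

\begin{thm}\label{explicit}
Let $X$ be large, let $\log X\le\lambda\le(\log X)^2$, and write $\cE=\cE(X,\lambda)$. Then either $\meas\cE\ge1/2$, or there are a number $s\ge2$ and a real trigonometric polynomial $Y$ with $\int Y=1$ such that
\begin{gather}
 \Var Y\ll\frac{\lambda}{\log X\log s},\qquad \int_{[0,1)\setminus\cE}|Y|\le\frac12,\label{Y1}\\
 \|Y\|_A\le X^s,\qquad |\hat Y(n)|\le X^{-1/6}\quad(n\ne0).\label{Y2}
\end{gather}
\end{thm}

We first deduce the results of the introduction from it.

\begin{proof}[Proof of Theorems \ref{main} and \ref{finite}]
In the second alternative of Theorem \ref{explicit} we have $\int_\cE Y\ge1/2$, so Cauchy's inequality gives $\meas\cE\ge\frac14(1+\Var Y)^{-1}$. In both alternatives, then, $\meas\cE\gg(\log X)/\lambda$. Replacing $\lambda$ by $5\lambda$ and using Lemma \ref{parseval} proves Theorem \ref{finite}.

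For Theorem \ref{main}, put $\psi_1(n)=\psi(n)\sum_{j\le n}1/\psi(j)$. This is nondecreasing and at least $1$, and $\psi_1(n)/\psi(n)\to\infty$. Also $\sum1/\psi_1(n)=\infty$, by the Abel--Dini theorem. Let
\[
 X_n=\exp(e^n),\qquad \cE_n=\cE\big(X_n,\psi_1(n)\log X_n\big).
\]
By Lemmas \ref{parseval} and \ref{zeroone}, it suffices to show that $\limsup\cE_n$ has positive measure.

Call $n$ \emph{good} if $\psi_1(n)\le n^2$. The sum of $1/\psi_1(n)$ over good $n$ diverges, and Theorem \ref{explicit} applies to all large good $n$. If its first alternative holds infinitely often, then $\meas(\limsup\cE_n)\ge1/2$. Otherwise we obtain $s_n$ and $Y_n$ for all large good $n$. Take such an $n_1$, and let $n_{j+1}$ be the least good integer that is at least $n_j+\log(12s_{n_j})$. There are $O(\log s_{n_j})$ good integers in $[n_j,n_{j+1})$. Since $\psi_1$ is nondecreasing, the numbers
\[
 w_j=\min\big(1,(\log s_{n_j})/\psi_1(n_j)\big)
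\]
have divergent sum.

By \eqref{Y1} we have $\Var(w_jY_{n_j})\ll w_j$. For $i<j$ we have $X_{n_j}\ge X_{n_i}^{12s_{n_i}}$, so by \eqref{Y2} the covariance of $Y_{n_i}$ and $Y_{n_j}$ is at most $X_{n_j}^{-1/12}$ in modulus. These bounds have a finite sum over all $i<j$. Thus $Y^*=\sum_{j_0\le j\le j_1}w_jY_{n_j}$, whose mean is $w=\sum_{j_0\le j\le j_1}w_j$, satisfies $\|Y^*\|_2^2\le w^2+O(w+1)$. By \eqref{Y1}, its integral over $\bigcup_{j\ge j_0}\cE_{n_j}$ is at least $w/2$. Applying Cauchy's inequality and letting $j_1\to\infty$, we find that this union has measure at least $1/4$, for every $j_0$.
\end{proof}

\subsection{Dilation by primes}
The proof of Theorem \ref{explicit} starts with a variance bound in which the sizes of the frequencies play no role.

\begin{lem}\label{primes}
Let $\cP_b$ be finitely many disjoint finite sets of primes, let $F_b$ be real trigonometric polynomials, and put
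\[
 Z(\alpha)=\sum_b\sum_{p\in\cP_b}F_b(p\alpha).
\]
A \emph{representation} of an integer $n\ne0$ is an equation $n=pm$ with $p\in\cP_b$ and $\hat F_b(m)\ne0$ for some $b$. Suppose that at most $W$ integers have a representation, and that none has more than $\delta$. If $u,v$ are positive integers with $v>2u$ and $(v/u-2)^u>W$, then
\[
 \Var Z\le\sum_b\big(2\delta v+4u|\cP_b|\big)\|F_b\|_2^2 .
\]
\end{lem}
\begin{proof}
Form a bipartite graph. Its left vertices are the pairs $(b,m)$ with $m\ne0$ and $\hat F_b(m)\ne0$, and its right vertices are the represented integers. Join $(b,m)$ to $pm$ by an edge labelled $p$, for each $p\in\cP_b$. The edges at any vertex have distinct labels.

Suppose that some nonempty subgraph has all left degrees greater than $v$ and all right degrees greater than $2u$. Starting from a right vertex $n_0$, make $u$ double steps in this subgraph. In the $j$th, go left along the edge with the least label $p_j$ not yet used, and return along any edge whose label $q_j$ has not yet been used. There are at least $v-2u$ choices for each $q_j$. The walk ends at $n_0q_1\cdots q_u/(p_1\cdots p_u)$, which determines the set $\{q_1,\dots,q_u\}$. So there are at least $(v-2u)^u/u!>W$ endpoints, a contradiction.

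We can therefore dismantle the graph by repeatedly deleting a left vertex of degree at most $v$ or a right vertex of degree at most $2u$. Call an edge red if it is deleted with its left end, and blue otherwise. Each left vertex has at most $v$ red edges, and each right vertex has at most $2u$ blue edges. For $n\ne0$, the coefficient $\hat Z(n)$ is the sum of $\hat F_b(m)$ over the edges at $n$. Hence
\[
 |\hat Z(n)|^2\le2\delta\sum_{\text{red at }n}|\hat F_b(m)|^2+4u\sum_{\text{blue at }n}|\hat F_b(m)|^2,
\]
and we sum over $n$.
\end{proof}

\begin{rek}\label{truncate}
If $\|F\|_A\le B$, then discarding the Fourier coefficients of modulus less than $\theta^2/B$ changes $F$ by at most $\theta$ in $L^2$ and leaves at most $B^2/\theta^2$ frequencies. This is how we will bound $W$.
\end{rek}

Lemma \ref{primes} is enough by itself when $S_N$ is not very concentrated.

\begin{lem}\label{diffuse}
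Let $N$ be large, and suppose that the integral of $|S_N|^2$ over the set where $|S_N|\le N/(\log N)^8$ is at least $N/2$. Then $V_N\gg(\log N)^3$ on a set of measure at least $1/2$.
\end{lem}
\begin{proof}
Put $T=(\log N)^8$, $\mu=N/T$, $\eta=N/\mu^2=T^2/N$ and $F=\sin^2(|S_N|/\mu)$. We have $\sin^2x\le x^2$ always, and $\sin^2x\ge x^2/2$ on $[0,1]$. Thus $\int F\ge\eta/4$ and $\int F^2\le\eta$. Expanding $F$ as a power series in $|S_N|^2$ gives $\|F\|_A\le e^{2T}$.

Let $Z(\alpha)=\sum_pF(p\alpha)$, summed over the first $h=\lceil10^5N/T\rceil$ primes. Truncate $F$ as in Remark \ref{truncate} with $\theta=N^{-10}$. Then Lemma \ref{primes} applies with $\delta=h$, $W=N^{21}e^{4T}$, $u=\lceil7T\rceil$ and $v=4u$. The truncation error is negligible, and we get $\Var Z\le100Th\eta$. Since $h\eta\ge10^5T$, Chebyshev's inequality shows that $Z\ge h\eta/8$ on a set of measure at least $1/2$. On that set
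\[
 V_N(\alpha)^2\gg\frac{\mu^2Z(\alpha)}{(h\log N)^2}\gg\frac{N}{h(\log N)^2}\gg(\log N)^6.\qedhere
\]
\end{proof}

Suppose that the hypothesis of Lemma \ref{diffuse} fails. Since $\int|S_N|^2=N$ and $\sum_{t\ge1}1/(4t^2)<1/2$, there is an integer $t\ge1$ with $2^t\le2(\log N)^8$ such that the integral of $|S_N|^2$ over $\{2^{-t}N<|S_N|\le2^{1-t}N\}$ is at least $N/(4t^2)$. We choose one such $t$ and call it the \emph{level} of $N$. We then write
\[
 T=2^t,\quad \tau=t+1,\quad \eps=\frac1{200t},\quad \mu_N=\frac NT,\quad \eta_N=\frac N{\mu_N^2}=\frac{T^2}N,
\]
so that
\begin{equation}\label{level}
 \meas\{\mu_N<|S_N|\le2\mu_N\}\ge\frac{\eta_N}{16t^2}=2500\,\eps^2\eta_N .
\end{equation}

\subsection{Progressions and their cells}
By a \emph{progression} of rank $r$, with generators $g_1,\dots,g_r\in\Z$ and lengths $L_l\ge2$, we mean a set
\[
 P=\{h_1g_1+\dots+h_rg_r:h_l\in\Z,\ 0\le h_l<L_l\}\quad\text{with}\quad|P|=L_1\cdots L_r .
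\]
For each $l$, cut the circle into the $2L_l$ arcs $[j/(2L_l),(j+1)/(2L_l))$. A \emph{cell} of $P$ is the set of real $y$ such that, for each $l$, the point $g_ly$ lies in a prescribed one of these arcs modulo $1$. Every cell $\cC$ satisfies
\begin{equation}\label{cellsize}
 \meas\cC\le2^r/|P|.
\end{equation}
Indeed, if $\theta_l$ are the centers of the arcs, then $\prod_l\sum_{0\le h<L_l}e(h(g_ly-\theta_l))$ has mean square $|P|$, and its modulus on $\cC$ is at least $2^{-r/2}|P|$.

The next lemma says that fractions of only a few denominators can move a typical point into a given cell. For $d\ge1$ let
\[
 \cC(d)=\{y: d'y/d\in\cC\text{ for some }1\le d'\le d\text{ with }(d',d)=1\}.
\]

\begin{lem}\label{overlap}
There is an absolute constant $c_0$ with the following property. Let $\cC$ be a cell of a progression $P$ of rank at most $r$, and suppose that $\log H\ge c_0r^{17}$ and $H^5\le\max_lL_l$. Then for every measurable set $E$ of period $1$,
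\[
 \sum_{d\le H}\meas\big(E\cap\cC(d)\big)\le H^{1/2}\meas E+\frac{H^{-5}}{|P|}.
\]
\end{lem}
\begin{proof}
Call $l$ \emph{long} if $L_l\ge H^5$, and let $\cC^+\supseteq\cC$ be defined by the conditions with long $l$ alone. By \eqref{cellsize}, $\meas\cC^+\le2^rH^{5r}/|P|$. For $y\in\cC^+$, let $\cN(y)$ be the set of positive integers $n\le H^2$ such that $n'y/n\in\cC^+$ for some positive integer $n'\le H^2$ coprime to $n$.

Let $g$ be the greatest common divisor of the long generators, and write $y=(\xi+w)/g$ with $\xi\in[0,1)$ and $w\in\Z$. Whether $y\in\cC^+$ depends only on $\xi$. We claim that, for fixed $\xi$ and $n$, the $w$ with $n\in\cN(y)$ lie in a single class modulo $n$. If $n\in\cN(y)$, then $q=n'-n$ is coprime to $n$, has modulus at most $H^2$, and satisfies $\|qg_ly/n\|\le1/(2L_l)$ for all long $l$. If $\tilde w,\tilde y,\tilde q$ is a second solution, then
\[
 \Big\|\frac{q\tilde q\,(g_l/g)(w-\tilde w)}{n}\Big\|
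 =\Big\|\tilde q\,\frac{qg_ly}n-q\,\frac{\tilde qg_l\tilde y}n\Big\|\le\frac{H^2}{L_l}<\frac1n .
\]
So $n$ divides $(g_l/g)(w-\tilde w)$ for all long $l$, and hence divides $w-\tilde w$. This proves the claim.

Let $\kappa=120r$. By the claim and Rankin's trick, the mean of $|\cN(y)|^\kappa$ over $w$ is at most
\[
 \sum_{n_1,\dots,n_\kappa\le H^2}\frac1{\mathrm{lcm}(n_1,\dots,n_\kappa)}
 \le H^{\kappa/8}\prod_p\Big(1+\frac{(1-p^{-1/16})^{-\kappa}-1}p\Big).
\]
The Euler factors are $e^{O(\kappa)}$ for $p\le\kappa^{16}$ and $1+O(\kappa p^{-17/16})$ for larger $p$, so the product is $\exp(O(r^{17}))$. By Markov's inequality, the set $\cB$ of $y\in\cC^+$ with $|\cN(y)|>H^{1/4}$ satisfies
\[
 \meas\cB\le H^{-15r}\exp(O(r^{17}))\meas\cC^+\le H^{-7}/|P|,
\]
provided that $c_0$ is large. There are at most $H^2$ pairs $(d,d')$, so the cases in which $d'y/d\in\cB$ contribute at most $H^{-5}/|P|$ to the sum in the lemma.

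It remains to show that, for fixed $y$, at most $H^{1/2}$ values of $d\le H$ admit a $d'$ as above with $d'y/d\in\cC\setminus\cB$. Let $y_1=d_1'y/d_1$ be one such point. Any other has the form $d'y/d=n'y_1/n$, where $n'/n$ is the fraction $d'd_1/(dd_1')$ in lowest terms. Then $n\in\cN(y_1)$, and $d\mid nd_1$ because $(d,d')=1$. There are at most $H^{1/4}$ possible $n$, and for large $c_0$ each $nd_1\le H^3$ has at most $H^{1/4}$ divisors.
\end{proof}

To produce progressions we use the following consequence of known results. The \emph{energy} of a finite set $A\subset\Z$ is $\int|\sum_{a\in A}e(ay)|^4\,dy$.

\begin{prop}\label{sanders}
Let $K_0\ge2$, and let $A\subset\Z$ have at most $N$ elements and energy at least $N^3/K_0$. Then there are an integer $b$ and a progression $P$ of rank $O(\log^6K_0)$ such that
\[
 |P|\le K_0^{O(1)}N,\qquad |A\cap(b+P)|\ge N\exp(-O(\log^7K_0)).
\]
\end{prop}
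\begin{proof}
We have $|A|\ge N/K_0$. The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV} gives $B\subseteq A$ with $|B|\ge N/K_1$ and $|B+B|\le K_1|B|$, where $K_1=K_0^{O(1)}$. By Sanders's theorem \cite[Theorem 1.1]{Sanders}, $2B-2B$ contains a translate of a progression $P$ of rank $O(\log^62K_1)$ and size at least $|B|\exp(-O(\log^72K_1))$. The Pl\"unnecke--Ruzsa inequality \cite[Section 6.5]{TV} gives $|P|\le|B-P|\le K_1^5|B|$. Some translate of $P$ therefore contains at least $|B||P|/|B-P|\ge|P|/K_1^5$ elements of $B$.
\end{proof}

\begin{lem}\label{structure}
Let $N$ be large and of level $t$. There are an integer $1\le r\le\tau^{O(1)}$ and a number $M$ with $\max(2^r,T)\le M\le\exp(\tau^{O(1)})$, both depending only on $t$, and at most $M$ triples $(P_i,\Omega_i,f_i)$ with the following properties.
\begin{enumerate}
\item[(i)] $P_i$ is a progression of rank at most $r$ with $N/M\le|P_i|\le MN$, the set $\Omega_i$ is a union of at most $M$ cells of $P_i$, and $f_i$ is a real function of period $1$ with $|f_i|\le T$.
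\item[(ii)] The function $\phi=\sum_if_i1_{\Omega_i}$ satisfies $|\phi|\le2$ and
\[
 \int\phi^2\le4\eta_N,\qquad\int\phi\ge100\eps^2\eta_N,\qquad\int_{|S_N|<\eps\mu_N}|\phi|\le6\eps^2\eta_N .
\]
\item[(iii)] There is a list of at most $M(r+1)$ integers, including the generators of all the $P_i$, for which the following holds. Each $f_i$ is uniformly within $e^{-N}$ of a real trigonometric polynomial of Wiener norm at most $e^{4T}$, whose frequencies are integer combinations of the list with coefficients of modulus at most $N^3$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $\mu=\mu_N$ and $\eta=\eta_N$, and let $K_0=T^2\eps^{-6}$. Use Proposition \ref{sanders} to remove sets $B_i\subseteq b_i+P_i$ from $\{a_1,\dots,a_N\}$ until the remaining set $B_0$ has energy less than $N^3/K_0$. For some $M_0=\exp(\tau^{O(1)})$, this takes $m\le M_0$ steps and $N/M_0\le|P_i|\le M_0N$. The ranks are at most some $r=\tau^{O(1)}$. Put
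\[
 z_i(y)=\frac1\mu\sum_{a\in B_i}e(ay),\qquad z=z_1+\dots+z_m .
\]
Then $S_N/\mu=z+z_0$ and $\int|z|^2\le\eta$, and the Wiener norms of $z$ and the $z_i$ are at most $T$. Also $\int|z_0|^4\le\eps^6\eta$, so
\begin{equation}\label{z0}
 \meas\{|z_0|\ge\eps\}\le\eps^2\eta .
\end{equation}
Define
\[
 f=\sin^4|z|=\sum_{i=1}^mf_i,\qquad f_i=\frac{\sin^4|z|}{|z|^2}\,\mathrm{Re}(z_i\bar z).
\]
We have $0\le f\le\min(1,|z|^2)$ and $|f_i|\le|z_i|\min(1,|z|^2)\le T$.

Since $\sin^4x\ge1/20$ on $[1/2,5/2]$, the bounds \eqref{level} and \eqref{z0} give $\int f\ge120\eps^2\eta$. Where $|S_N|<\eps\mu$, either $|z_0|\ge\eps$, or $|z|\le2\eps$ and so $f\le4\eps^2|z|^2$. The integral of $f$ over this set is therefore at most $5\eps^2\eta$. Let $\Omega_i$ be the union of the cells of $P_i$ that contain a point where $|z_i|\ge\eps^2/M_0$. Then $|f-\phi|\le\eps^2\min(1,|z|^2)$, and (ii) follows.

To count these cells, write $|z_i(y)|=|\Gamma(g_1y,g_2y,\dots)|$, where the $g_l$ are the generators of $P_i$. Here $\Gamma$ is a trigonometric polynomial on a torus, with frequencies in $\prod_l[0,L_l)$ and $\|\Gamma\|_2^2\le\eta$. It is reproduced by a product of de la Vall\'ee Poussin kernels, so Cauchy's inequality gives
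\[
 |\Gamma(\theta)|^2\le e^{O(r)}\int|\Gamma(\theta')|^2\prod_l\frac{L_l}{(1+L_l\|\theta_l-\theta'_l\|)^2}\,d\theta' .
\]
Summing over one point $\theta$ from each box of our grid gives at most $e^{O(r)}|P_i|\eta$. Hence $\Omega_i$ consists of at most $e^{O(r)}M_0^3T^2\eps^{-4}$ cells. This proves (i) for a suitable $M$.

Finally, $\sin^4x=\sum_{j\ge2}c_jx^{2j}$ with $|c_j|\le4^{2j}/(2j)!$. The $j$th term of the resulting series for $f_i$ has Wiener norm at most $(4T)^{2j}/(2j)!$, and its frequencies are sums of $2j$ elements of $\pm(B_1\cup\dots\cup B_m)$. Keeping the terms with $2j\le N$ proves (iii), the list consisting of the $b_i$ and the generators.
\end{proof}

\subsection{Construction of the polynomial $Y$}

\begin{proof}[Proof of Theorem \ref{explicit}]
If Lemma \ref{diffuse} applies to some power of two in $[X^{1/2},X]$, then $\meas\cE\ge1/2$. Otherwise each of these powers has a level, and some level $t$ is shared by a set $\cM$ of them with $|\cM|\gg t^{-2}\log X$. Apply Lemma \ref{structure} to each $N\in\cM$, and call the resulting objects $P_{N,i}$, $\Omega_{N,i}$, $f_{N,i}$ and $\phi_N$. The numbers $T,\eps,r,M$ are the same for all of these $N$. Let $\Omega_N=\bigcup_i\Omega_{N,i}$. This is a union of at most $M^2$ cells, and \eqref{cellsize} gives $\meas\Omega_N\le M^4\eta_N$.

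Put $J=X^{1/(20r)}$ and $Q=\exp(\tau^{c})$, where $c$ is a large absolute constant. Since $\tau\ll\log\log X$, we have $M,Q=J^{o(1)}$. Each $P_{N,i}$ has a length of at least $X^{1/(3r)}$, so Lemma \ref{overlap} applies to all of our cells whenever $Q\le H\le J$.

For $N\in\cM$ and a power of two $R$, let
\[
 K(N,R)=\frac{\eps\mu_N}{4\lambda R}.
\]
Call $(N,R)$ \emph{admissible} if $J^{1/2}\le K(N,R)\le J/2$. This forces $X^{2/5}\le R\le X$. For such a pair, let $\cK(N,R)$ be the set of integers in $(K,2K]$ with no prime factor up to $Q$, where $K=K(N,R)$. As $\log K/\log Q$ is large, the fundamental lemma of the sieve \cite[Theorem 2.5]{HR} gives $|\cK(N,R)|\gg K/\log Q$. The point of the definition is that
\begin{equation}\label{detect}
 k\in\cK(N,R),\quad p\le2R,\quad|S_N(kp\alpha)|\ge\eps\mu_N\quad\Longrightarrow\quad V_N(\alpha)\ge\lambda .
\end{equation}

In Steps 1--3 we fix an $R$ that occurs in an admissible pair, and $N,N'$ range over its partners. The intervals $(K,2K]$ are disjoint and increase with $N$, so each $k$ in $\cK=\bigcup_N\cK(N,R)$ determines its $N=N(k)$. Put
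\[
 \sigma_R=\sum_NK(N,R)\,\eta_N,\qquad\rho_R=\eps^2\sum_{k\in\cK}\eta_{N(k)} .
\]
Then $\eps^2\sigma_R/\log Q\ll\rho_R\le\sigma_R$, and every term of $\sigma_R$ equals $\eps T/(4\lambda R)$.

\smallskip
\emph{Step 1: Repeated hits are rare.}
Say that $k\in\cK$ \emph{hits} $x$ if $kx\in\Omega_{N(k)}$. Let $U(k,N')$ be the set of $x$ that are hit both by $k$ and by some $k'<k$ in $\cK(N',R)$, and put
\[
 \omega=\sum_{k\in\cK}\sum_{N'}\meas U(k,N').
\]
Let $x\in U(k,N')$ and $N=N(k)$, and write $k'/k=d'/d$ in lowest terms. Then $d\mid k$ and $d>1$, so $Q<d\le J$. Also $1\le N/N'\le2d$. The point $y=kx$ lies in $\Omega_N\cap\cC(d)$ for one of the cells $\cC$ making up $\Omega_{N'}$.

Split $d$ into ranges $(H/2,H]$ with $H=2^{-j}J>Q$. In each range there are $O(\log H)$ possible $N'$, and their progressions have size at least $N/(2HM)$. A given $d$ divides $O(K(N,R)/H)$ members of $\cK(N,R)$. Lemma \ref{overlap} with $E=\Omega_N$ now gives
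\[
 \omega\ll\sum_N\sum_H\frac{K(N,R)}H\,(\log H)\,M^2\cdot H^{1/2}M^4\eta_N\ll M^6Q^{-1/3}\sigma_R .
\]
We fix $c$ so large that this implies
\begin{equation}\label{omega}
 M^4\omega\le\rho_R .
\end{equation}

\smallskip
\emph{Step 2: A function with small mean square.}
For $k\in\cK(N,R)$, let $\Psi_{k,i}(x)=1$ if $k$ is the least member of $\cK(N,R)$ with $kx\in\Omega_{N,i}$, and let $\Psi_{k,i}(x)=0$ otherwise. Define
\[
 F(x)=\sum_{k\in\cK}\sum_if_{N(k),i}(kx)\,\Psi_{k,i}(x),
\]
and let $G_R$ be the set of $x$ such that $|S_{N(k)}(kx)|\ge\eps\mu_{N(k)}$ for some $k\in\cK$. We claim that
\begin{equation}\label{F}
 \int F\ge99\rho_R,\qquad\int_{[0,1)\setminus G_R}|F|\le7\rho_R,\qquad\int F^2\ll\sigma_R .
\end{equation}

Let $F^\circ(x)=\phi_{N(k)}(kx)$, where $k$ is the least member of $\cK$ that hits $x$, and let $F^\circ(x)=0$ if there is none. By Lemma \ref{structure}(ii),
\[
 \int F^\circ\ge100\rho_R-2\omega,\qquad\int_{[0,1)\setminus G_R}|F^\circ|\le6\rho_R,\qquad\int(F^\circ)^2\ll\sigma_R .
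\]
The terms of $F$ that come from the least hit add up to $F^\circ$. Let $\nu(x)$ be the number of $N$ such that $\cK(N,R)$ contains a hit other than the least one. For each pair $(N,i)$ at most one $\Psi_{k,i}(x)$ is nonzero, so $|F-F^\circ|\le MT\nu\le M^2\nu$. The point $x$ lies in at least $\max\big(\nu,\binom\nu2\big)$ of the sets $U(k,N')$. Hence $\int\nu\le\omega$ and $\int\nu^2\le3\omega$, and \eqref{F} follows from \eqref{omega}.

\smallskip
\emph{Step 3: Approximation by a polynomial.}
We work with $F$ rather than $F^\circ$ because $\Psi_{k,i}(x)$ depends only on the points $g_lx$ modulo $1$, where the $g_l$ are the generators of the one progression $P_{N,i}$. In the $l$th coordinate, cut the circle at all multiples of $1/(2L_lk')$ with $k'\le J$. There are at most $X^2$ such points. So $\Psi_{k,i}$ is a sum of at most $X^{2r}$ products $\prod_l1_{I_l}(g_lx)$, where the $I_l$ are arcs.

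Replace each $1_{I_l}$ by a Fej\'er mean of degree $X^{O(r)}$. This can be chosen within $X^{-2r-20}$ of $1_{I_l}$ in $L^2$. It has values in $[0,1]$ and Wiener norm at most $X$. Replace each $f_{N,i}$ by the polynomial in Lemma \ref{structure}(iii). There are at most $X$ pairs $(k,i)$, so we obtain a polynomial of Wiener norm at most $X^{3r+1}e^{4T}$ that is within $X^{-15}$ of $F$ in $L^2$. Now apply Remark \ref{truncate} with $\theta=X^{-15}$.

The result is a real trigonometric polynomial $F_R$ with $\|F-F_R\|_2\le X^{-10}$ and with at most $X^{O(r)}e^{8T}$ frequencies. These frequencies are integer combinations, with coefficients of modulus at most $X^{O(r)}$, of a list of $\gamma\le M(r+1)|\cM|$ integers. The list does not depend on $R$.

\smallskip
\emph{Step 4: Summation over primes.}
Let $\pi_R\asymp R/\log X$ be the number of primes in $(R,2R]$, and put
\[
 Z(\alpha)=\sum_R\sum_{R<p\le2R}F_R(p\alpha),\qquad\Sigma=\sum_R\pi_R\sigma_R,\qquad Y=Z\Big/\!\int Z .
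\]
There are $\gg|\cM|\log J$ admissible pairs, and each contributes $\gg\eps T/(\lambda\log X)$ to $\Sigma$. Since $\rho_R\ge X^{-2}$, the error in Step 3 is negligible in \eqref{F}. Thus
\begin{equation}\label{mean}
 \Sigma\ge\tau^{-O(1)}\,\frac{T\log X}\lambda,\qquad\int Z\ge98\sum_R\pi_R\rho_R\ge\tau^{-O(1)}\Sigma .
\end{equation}
If $\alpha\notin\cE$, then \eqref{detect} shows that $p\alpha\notin G_R$ for all the $R$ and $p$ in the sum. So the integral of $|Z|$ outside $\cE$ is at most $8\sum_R\pi_R\rho_R$. This proves the second part of \eqref{Y1}.

We now apply Lemma \ref{primes} to $Z$. Suppose that $n\ne0$ has representations with the distinct primes $p_1,\dots,p_j$, so that $j\le2X$. The $2^j$ subset sums of $n/p_1,\dots,n/p_j$ are distinct. By Step 3 they are combinations of $\gamma$ fixed integers with coefficients of modulus at most $X^{O(r)}$. Hence $j\ll\gamma r\log X$, and we may take $\delta=X^{o(1)}$.

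Let $s=c'(r+T/\log X)$, where $c'$ is a large absolute constant. By Step 3 we may take $W=X^s-1$. Choose $u=\lceil5s\rceil=X^{o(1)}$ and $v=\lceil X^{1/4}\rceil$. Then $(v/u-2)^u\ge X^{u/5}>W$ and $\delta v\le\pi_R$. Lemma \ref{primes} and \eqref{F} give $\Var Z\ll s\Sigma$, so by \eqref{mean}
\[
 \Var Y\le\frac{\tau^{O(1)}s}{T}\cdot\frac\lambda{\log X}.
\]
We have $\log s\ll\tau$ and $r\le\tau^{O(1)}$. Since $T=2^{\tau-1}$ and $\tau\ll\log\log X$, it follows that
\[
 \frac{\tau^{O(1)}s\log s}T\le\tau^{O(1)}\Big(\frac1T+\frac1{\log X}\Big)\ll1 .
\]
This proves the first part of \eqref{Y1}.

Finally, $\int Z\ge X^{-o(1)}$ by \eqref{mean}, and $\sigma_R\le X^{-2/5+o(1)}$. For $n\ne0$ we get
\[
 |\hat Y(n)|\le X^{o(1)}\,\delta\max_R\|F_R\|_2\le X^{-1/6}.
\]
There are at most $W$ nonzero frequencies, so $\|Y\|_A\le1+W=X^s$. This proves \eqref{Y2}.
\end{proof}

\section{Sharpness and remarks}

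Theorem \ref{main} and \eqref{khintchine} together give a complete criterion. Let $\psi$ be positive and nondecreasing, and let $2\le q\le\infty$. Then there is a sequence of distinct integers with
\[
 \|\Delta_N(\cdot\,;\alpha)\|_q\ll_\alpha(\log N)\,\psi(\log\log N)
\]
on a set of positive measure if and only if $\sum1/\psi(n)$ converges. When it does, $a_n=n$ has this property almost everywhere. For $q=2$ this may be compared with the lower bound $(\log N)^{1/2}$ that Roth's method \cite{Roth} gives for arbitrary sequences of points.

The sequence $a_n=n$ also shows that the quantifiers in Theorem \ref{main} cannot be strengthened. If $\alpha$ is badly approximable, then $ND_N(\alpha)\ll_\alpha\log N$, so the exceptional set can have Hausdorff dimension $1$. For every irrational $\alpha$, the quantity $ND_N(\alpha)$ is bounded along the denominators of the convergents, so the upper limit cannot be replaced by a lower limit. On the other hand, the proof shows that the upper limit is already infinite along the powers of two.

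We used the integrality of the $a_n$ in Lemmas \ref{primes} and \ref{overlap}, and the exponent $2$ in Lemma \ref{diffuse}. We make no claim about real sequences, or about $q<2$.

\end{document}
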